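\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dev}{\operatorname{Dev}}
\newcommand{\mres}{\mathbin{\llcorner}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}

\begin{document}

\begin{center}
{\Large\bf Griffith's criterion and local symmetry for quasistatic crack growth in 2d-linearized elasticity}
\end{center}
\begin{center}
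Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every quasistatic evolution of the Francfort--Marigo model in planar linearized elasticity obeys the classical laws of crack propagation at almost every interior point which is broken continuously in time. The crack is an arbitrary rectifiable set of finite length, the elasticity tensor is arbitrary, and no regularity in space or time is assumed. At almost every such point, the space-time blow-ups are straight crack tips travelling at constant speed. Their energy release rate equals the toughness, and the transversal configurational force vanishes. For isotropic materials the blow-up is unique and is the pure opening mode, so that Griffith's criterion and the principle of local symmetry both follow from the variational model. In particular, continuous growth is carried by countably many tips. The main difficulty is to localize the energy balance. This is achieved by a power bound on the time needed to break a small ball.
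\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

In the classical theory of brittle fracture, a planar crack is a curve which grows by the motion of its tips. Two laws govern this motion. Griffith's criterion \cite{Gr} says when a tip moves: its energy release rate must equal the toughness of the material. A second law says where it goes. For isotropic materials the usual choice is the \emph{principle of local symmetry} \cite{GS}, according to which the sliding stress intensity factor $K_{II}$ vanishes at a moving tip. For anisotropic materials it is replaced by the vanishing of the transversal configurational force \cite{HK}.

Francfort and Marigo \cite{FM} proposed to postulate neither of these laws, nor even the existence of tips. In their model the displacement $u(t)$ and the crack $\Gamma(t)$ are only subject to
\begin{itemize}
\item[(a)] irreversibility: $\Gamma(t)$ increases with $t$;
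\item[(b)] global stability: no configuration with a larger crack has a smaller total energy;
\item[(c)] energy balance: the total energy changes by the work of the applied load.
\end{itemize}
The crack can be any rectifiable set of finite length, and it may jump in time. This freedom makes an existence theory possible. It also leaves open whether the model is a weak formulation of the classical theory: when a variational crack grows continuously, does it do so by tips which obey the two laws?

\subsection*{Propagation laws for variational evolutions}

Evolutions were first constructed for planar cracks with a bounded number of connected components, in \cite{DT} for antiplane shear and in \cite{Ch} for linearized elasticity. The restriction was removed in \cite{FL} for antiplane shear and in \cite{DFT} for finite elasticity. Friedrich and Solombrino \cite{FS} removed it for planar linearized elasticity, which is the setting of this paper. The crack they obtain is a countable union of jump sets of $GSBD$ functions.

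The classical laws have been recovered from (a)--(c) under additional assumptions on the crack. Dal Maso and Toader \cite{DT} derived Griffith's criterion for tips which are assumed to move along finitely many regular arcs. Chambolle, Francfort and Marigo \cite{CFM1,CFM2} derived local symmetry from energy minimality for regular cracks growing continuously. Energy release rates and stress intensity factors have been defined for $C^{1,1}$ cracks \cite{LT,ALL}, and for connected cracks with density $\frac12$ at the tip \cite{CL,BCL}. For the static problem, Labourie, Lemenant and Nahon \cite{LLN} recently proved that the tips of minimizers with connected crack are in pure opening mode. Related results on weak evolutions concern crack initiation \cite{CGP} and, in antiplane shear, the closedness of the crack \cite{BG}. To our knowledge, it has not been shown that an evolution as in \cite{FS} has any tip at all.

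\subsection*{Challenges for arbitrary cracks}

A rectifiable crack has a tangent at almost every point, which suggests a blow-up argument. The tangent, however, describes only the final crack. It says nothing about the order in which its points were broken, and the time $t_x$ at which $x$ breaks is a priori just a measurable function of $x$. An almost straight piece of crack could be produced by a cloud of microcracks, or by infinitely many tips which advance in turn.

The fact that growth is never wasteful is contained in (c), which is a single scalar identity for the whole body. We will see that, if a ball of radius $r$ is broken within a time $\delta$, then (b) and (c) yield minimality in this ball up to an error of order $\delta^{3/2}$. This is informative only if $\delta\ll r^{2/3}$. No such bound is available a priori, because the growth may be shared among arbitrarily many places.

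A second difficulty is that the existing crack is free of charge. It need not be closed, and it may accumulate at the point under consideration. For this reason the compactness and regularity theory for Griffith almost-minimizers \cite{LL,FLS} does not apply.

\subsection*{The present paper}

Our main result, Theorem \ref{th:main}, answers the above question affirmatively for every evolution satisfying (a)--(c). Let $x$ be a typical interior point of the part of the crack which is not created by jumps in time. We show that the blow-ups of the evolution at $(x,t_x)$ consist of a half-line which advances at constant positive speed, together with a $\frac12$-homogeneous displacement. The $J$-integral of this displacement is the unit vector in the direction of propagation, the toughness being normalized to one. The two components of this identity are Griffith's criterion and the law of path selection. For isotropic materials the blow-up is unique and $K_{II}=0$. Corollary \ref{cor:tips} deduces that continuous growth is carried by countably many tips.

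The proof starts from the observation that the errors in minimality \emph{add up} over disjoint balls (Lemma \ref{lem:packing}). Almost minimality therefore holds in most balls, even when nothing can be said about an individual one. In such balls we prove two facts. Where the crack is sparse, almost no new crack is created (Lemma \ref{lem:clear}). The points which are about to be reached by a substantial crack form a set of arbitrarily small dimension (Lemma \ref{lem:count}).

These facts allow us to pass from a time scale $\delta$ to the time scale $\delta^{4/3}$, at the price of a small set of points. By iteration we obtain the key estimate, Proposition \ref{prop:key}: a ball of radius $r$ around a typical point $x$ is still almost intact at time $t_x-r^{7/10}$. Since $\frac7{10}>\frac23$, the energy balance can then be localized to that single ball. A classification of the blow-ups shows that $t_x$ is approximately differentiable along the crack, and the theorem follows.

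Several ingredients are borrowed. Section \ref{sec:small} follows the scheme of De Giorgi, Carriero and Leaci \cite{DCL} and of its elastic version \cite{CFI2}, and it rests on the Korn-type results of \cite{CCS,CFI}. Blow-ups of free discontinuity problems go back to Bonnet \cite{Bo}. Our limits solve a vectorial version of the thin free boundary problem of \cite{CRS}, see \cite{DST}, to which we apply the monotonicity argument of Weiss \cite{We}. Lemma \ref{lem:count} is a dimension reduction in the manner of Federer, and the use of the connectedness of the set of blow-ups is in the spirit of Preiss \cite{Pr}. We use \cite{LLN} only in the last step, to exclude the pure sliding mode.

The result is two-dimensional and holds almost everywhere. It does not describe the crack created by jumps or along the Dirichlet boundary. It also makes no claim about the size of the continuous part, which depends on the load.

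\section{Preliminaries}\label{sec:pre}

\subsection{Basic definitions}

Throughout, $\C$ is a symmetric and positive definite linear map on $\R^{2\times2}_{\rm sym}$, and $Q(e)=\frac12\C e:e$. A \emph{rigid motion} is an affine map with skew-symmetric gradient. The Lebesgue measure in $\R$ or $\R^2$ is denoted by $|\cdot|$, and the essential boundary in $\R^2$ by $\partial^*$. Inclusions between cracks are meant up to $\HH$-null sets. A set $K$ has \emph{density zero} at $x$ if $\HH(K\cap B_r(x))=o(r)$ as $r\to0$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $\C$. Subsequences are not relabeled. We use the rescalings
\[
v_{x,r}(y)=r^{-1/2}v(x+ry),\qquad K_{x,r}=r^{-1}(K-x).
\]
We will need the Denjoy--Khintchine theorem \cite[Chapter IX, Theorem 10.1]{Sa}.

\begin{theorem}\label{th:DK}
Let $f$ be a finite measurable function on a measurable set $E\subset\R$. At almost every point of $E$, either $f$ is approximately differentiable, or on both sides its upper approximate derivate is $+\infty$ and its lower approximate derivate is $-\infty$.
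\end{theorem}

\subsection{Function spaces}

We refer to \cite{DM} for the space $GSBD(O)$, the approximate symmetric gradient $e(v)$, and the jump set $J_v$. The vector space $GSBD^2(O)$ consists of those $v\in GSBD(O)$ with $e(v)\in L^2$ and $\HH(J_v)<\infty$. It is stable under multiplication by characteristic functions of sets of finite perimeter. It is also stable under multiplication by a smooth cut-off function $\zeta$, provided $v$ is square integrable on the support of $\nabla\zeta$. The next statement is contained in \cite[Theorem 11.3]{DM} and \cite[Theorem 1.1]{CC}.

\begin{theorem}\label{th:lsc}
Let $O$ be bounded and open. Let $v_k\in GSBD^2(O)$ converge in measure to $v$, with $\|e(v_k)\|_{L^2}+\HH(J_{v_k})$ bounded. Then $v\in GSBD^2(O)$, $e(v_k)\wto e(v)$ in $L^2$, and $\HH(J_v\cap O')\le\liminf_k\HH(J_{v_k}\cap O')$ for every open set $O'\subset O$.
\end{theorem}

We use two ways of removing a small jump set. The first is \cite[Theorem 4.1]{CCS}, combined with the isoperimetric inequality.

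\begin{theorem}\label{th:ccs}
Let $O$ be a disc or a square. For every $v\in GSBD^2(O)$ there are a set of finite perimeter $\omega\subset O$ and $\tilde v\in H^1(O;\R^2)$ such that $\tilde v=v$ in $O\setminus\omega$ and, for a universal constant $C$,
\[
\HH(\partial^*\omega)+|\omega|^{1/2}\le C\HH(J_v),\qquad \int_O|e(\tilde v)|^2\le C\int_O|e(v)|^2 .
\]
\end{theorem}

\begin{rem}\label{rem:ccs}
Suppose that $e(v_k)$ is bounded in $L^2(O)$ and that $\HH(J_{v_k})\to0$. By Korn's inequality there are a subsequence, rigid motions $a_k$ and $v\in H^1(O;\R^2)$ such that $\tilde v_k-a_k\to v$ weakly in $H^1$ and strongly in $L^2$. Since $|\omega_k|\to0$, we also have $e(v_k)\wto e(v)$ in $L^2$.
\end{rem}

The second way creates arbitrarily little new crack.

\begin{lemma}\label{lem:remove}
There are universal constants $\eta_1,C>0$ with the following property. Let $\vartheta\in(0,1)$, $\eps>0$, and $v\in GSBD^2(B_\rho)$ with $\HH(J_v)<\eta_1(1-\vartheta)\rho$. Then there is $w\in GSBD^2(B_\rho)$ with $\{w\ne v\}\Subset B_\rho$ and
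\[
\HH\big(J_w\setminus(J_v\setminus B_{\vartheta\rho})\big)\le\eps,\qquad \int_{B_\rho}|e(w)|^2\le C\int_{B_\rho}|e(v)|^2 .
\]
\end{lemma}

\begin{proof}
For $v\in SBD^2(B_\rho)$ the statement holds with $\eps=0$ by \cite[Proposition 3.2]{CFI}. In the general case, \cite[Lemma 5.3]{FS} and its proof provide a set $P$ of finite perimeter such that $v\chi_P\in SBV\cap L^\infty$ and the jump set of $v-v\chi_P$ has arbitrarily small length. We apply the previous case to $v\chi_P$ and add $v-v\chi_P$ to the result.
\end{proof}

\subsection{Stable configurations}

A \emph{competitor} for $v$ in a ball $B$ is a function $w\in GSBD^2(B)$ with $\{w\neq v\}\Subset B$. We set
\[
\mathcal G(v;B)=\int_BQ(e(v))+\HH(J_v\cap B).
\]
A \emph{stable configuration} in an open set $O$ is a pair $(v,K)$, where $v\in GSBD^2(O)$ and $K\supset J_v$ is a Borel set of finite length, such that
\[
\int_BQ(e(v))\le\int_BQ(e(w))+\HH\big((J_w\setminus K)\cap B\big)
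\]
for all balls $B\subset O$ and all competitors $w$ in $B$. For a Borel set $K_0\subset K$, the \emph{deviation from minimality} relative to $K_0$ is
\begin{align*}
\Dev(v,K,K_0;B)=\sup_w\Big\{&\int_BQ(e(v))+\HH\big((K\setminus K_0)\cap B\big)\\
&-\int_BQ(e(w))-\HH\big((J_w\setminus K_0)\cap B\big)\Big\},
\end{align*}
where $w$ ranges over all competitors in $B$. Thus $K_0$ is free of charge, while the rest of $K$ may be removed. We write $\Dev(v,K;B)$ if $K_0=\emptyset$. Clearly
\begin{equation}\label{eq:dev}
\Dev(v,K;B)\le\Dev(v,K,K_0;B)+\HH(K_0\cap B).
\end{equation}
Rescaling by $r$ preserves stability and divides the deviation by $r$. Competitors which vanish on a slightly smaller ball show that a stable configuration satisfies
\begin{equation}\label{eq:upper}
\int_{B_r(x)}Q(e(v))\le2\pi r,\qquad \HH(K\cap B_r(x))\le 2\pi r+\Dev(v,K;B_r(x)).
\end{equation}

\section{The model and statement of the main result}\label{sec:model}

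Let $\Omega\subset\Omega'$ be bounded Lipschitz domains in $\R^2$, and let $g\in W^{1,1}([0,T];H^1(\R^2;\R^2))$. The set $\mathcal A(t)$ of admissible displacements consists of all $v\in GSBD^2(\Omega')$ with $v=g(t)$ in $\Omega'\setminus\overline\Omega$. The toughness is equal to one.

\begin{definition}\label{def:evol}
A \emph{quasistatic evolution} consists of functions $u(t)\in\mathcal A(t)$ and rectifiable Borel sets $\Gamma(t)\subset\overline\Omega\cap\Omega'$, $t\in[0,T]$, with $J_{u(t)}\subset\Gamma(t)$ and $\ell(t):=\HH(\Gamma(t))<\infty$, such that
\begin{itemize}
\item[(a)] $\Gamma(s)\subset\Gamma(t)$ for $s\le t$;
\item[(b)] $\int_\Omega Q(e(u(t)))\le\int_\Omega Q(e(v))+\HH(J_v\setminus\Gamma(t))$ for all $t$ and all $v\in\mathcal A(t)$;
\item[(c)] the total energy $\mathcal E(t)=\int_\Omega Q(e(u(t)))+\ell(t)$ satisfies
\[
\mathcal E(t)=\mathcal E(0)+\int_0^t\int_\Omega\C e(u(s)):e(\dot g(s))\dd x\dd s .
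\]
\end{itemize}
\end{definition}

Such evolutions are constructed in \cite[Theorem 3.1]{FS}. We fix an arbitrary one, which need not come from a time discretization, and write $\Gamma=\Gamma(T)$. Given a countable dense set $D\subset[0,T]$ containing $T$, the \emph{fracture time} of $x\in\Gamma$ is $t_x=\inf\{t\in D:x\in\Gamma(t)\}$. By (a),
\begin{equation}\label{eq:sandwich}
\{x:t_x<t\}\subset\Gamma(t)\subset\{x:t_x\le t\}\qquad\text{for all }t .
\end{equation}
The \emph{continuous part} of the crack is
\[
\Gamma_c=\{x\in\Gamma\cap\Omega:\ t_x>0\text{ and $\ell$ is continuous at }t_x\}.
\]
The rest of $\Gamma\cap\Omega$ is either present initially or created at one of countably many jump times. The function $\ell_c(t)=\HH(\{x\in\Gamma_c:t_x\le t\})$ is continuous.

Definition \ref{def:evol} is rate independent, so that speeds make sense only after a clock has been chosen. Let $\|f\|^2=\int_\Omega Q(f)$. Taking $t+\int_0^t\|e(\dot g)\|+\ell_c(t)$ as the new time variable, we may and will assume that
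\begin{equation}\label{eq:clock}
\|e(\dot g(t))\|\le1\ \text{ for a.e.\ }t,\qquad \ell_c\text{ is $1$-Lipschitz}.
\end{equation}

For a unit vector $n$ let $K_n=\{\tau n:\tau\le0\}$. A \emph{minimizing tip} with direction $n$ is a field $U$, positively homogeneous of degree $\frac12$ and of class $H^1$ in $B_1\setminus K_n$, such that $J_U=K_n$ and $\mathcal G(U;B)\le\mathcal G(w;B)$ for all balls $B\subset\R^2$ and all competitors $w$. Its \emph{$J$-integral} is the vector
\[
\mathbf J(U)=\int_{\partial B_1}\Big(Q(e(U))\,y-(\nabla U)^T\,\C e(U)\,y\Big)\dd\HH(y).
\]
The component $\mathbf J(U)\cdot n$ is the energy release rate, and $\mathbf J(U)\cdot n^\perp$ is the transversal configurational force.

In the isotropic case $\C e=2\mu e+\lambda(\operatorname{tr}e)I$, with $\mu>0$ and $\lambda+\mu>0$, we set $E'=4\mu(\lambda+\mu)/(\lambda+2\mu)$. In polar coordinates $(\varrho,\vartheta)$, with $\vartheta\in(-\pi,\pi)$ measured from $n$, the critical opening mode is
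\[
U^I_n=\frac{\sqrt{E'}}{2\mu}\sqrt{\frac{\varrho}{2\pi}}\Big(\frac{\lambda+3\mu}{\lambda+\mu}-\cos\vartheta\Big)\Big(\cos\frac\vartheta2\;n+\sin\frac\vartheta2\;n^\perp\Big).
\]
Its stress intensity factors are $K_I=\sqrt{E'}$ and $K_{II}=0$. We can now state the main result.

\begin{theorem}\label{th:main}
Let $(u(t),\Gamma(t))$ be a quasistatic evolution, parametrized so that \eqref{eq:clock} holds. For $\HH$-a.e.\ $x\in\Gamma_c$ there are a unit vector $n$ and a speed $V\in(0,1]$ such that the following holds.
\begin{itemize}
\item[(i)] (Travelling tip) For every $s\in\R$, as $r\to0$,
\[
\HH\mres\Gamma(t_x+rs)_{x,r}\ \overset{*}{\wto}\ \HH\mres(K_n+sVn)\quad\text{locally in }\R^2 .
\]
\item[(ii)] (Singular field) For every sequence $r_k\to0$ there are a subsequence and a minimizing tip $U$ with direction $n$ such that, for every $s\in\R$,
\[
e\big(u(t_x+r_ks)_{x,r_k}\big)\to e(U)(\cdot-sVn)\quad\text{strongly in }L^2_{\rm loc}(\R^2).
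\]
Up to rigid motions, the displacements converge locally in measure.
\item[(iii)] (Griffith's criterion and path selection) Every such $U$ satisfies $\mathbf J(U)=n$.
\item[(iv)] (Local symmetry) If $\C$ is isotropic, then $U=U_n^I$ or $U=-U_n^I$. The sign depends only on $x$, and the convergence in (ii) holds as $r\to0$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:tips}
There are countably many Lipschitz curves $p_i:[0,T]\to\R^2$ and measurable sets $I_i\subset[0,T]$ such that the sets $p_i(I_i)$ are disjoint and cover $\HH$-almost all of $\Gamma_c$, and
\[
\dot\ell_c=\sum\nolimits_i|\dot p_i|\,\chi_{I_i}\quad\text{a.e.\ in }[0,T].
\]
For a.e.\ $t\in I_i$ the point $x=p_i(t)$ has fracture time $t$ and satisfies the conclusions of Theorem \ref{th:main}, with $Vn=\dot p_i(t)$.
\end{corollary}

\begin{rem}
Only the statements with $s\ne0$ involve the choice of the clock. In the isotropic case, Theorem \ref{th:main} says that the stress intensity factors of $u(t_x)$ at $x$ exist and satisfy $K_I^2=E'$ and $K_{II}=0$. The negative sign in (iv) cannot be excluded, because the model is invariant under $(u,g)\mapsto(-u,-g)$.

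Since $U$ is minimizing, no extension of $K_n$, whatever its shape, releases more energy than its length. Hence the criterion of maximal energy release holds together with local symmetry. For anisotropic $\C$, the theorem also shows that continuous growth can only take place in directions $n$ for which a minimizing tip exists.
\end{rem}

\section{Almost minimality of the evolution}\label{sec:almost}

By (b), the pair $(u(t),\Gamma(t))$ is a stable configuration in $\Omega$. In this section we show that recently created crack cannot be rearranged with much gain. We write $e_t=e(u(t))$ and denote by $(\cdot,\cdot)$ the scalar product associated with $\|\cdot\|$. Comparison with $g(t)$ shows that $\|e_t\|$ is bounded.

\begin{lemma}\label{lem:waste}
Let $0\le s\le t\le T$, $t-s\le\delta$, and $m=\ell(t)-\ell(s)$. Then
\begin{equation}\label{eq:holder}
\|e_t-e_s\|\le m^{1/2}+2\delta .
\end{equation}
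Moreover, for every $v\in\mathcal A(t)$, with $h=\HH(J_v\setminus\Gamma(s))$,
\begin{equation}\label{eq:waste}
\|e_t\|^2+m\le\|e(v)\|^2+h+C\delta(\delta^2+m+h)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $f=e(g(t)-g(s))$. The energy balance reads
\begin{equation}\label{eq:bal}
\|e_t\|^2+m=\|e_s\|^2+2\int_s^t(e_r,e(\dot g(r)))\dd r .
\end{equation}
The function $u(t)-u(s)-g(t)+g(s)$ vanishes outside $\overline\Omega$ and jumps only on $\Gamma(t)$. Adding small multiples of it to $u(t)$, we get from (b) that $(e_t,e_t-e_s-f)=0$. Together with \eqref{eq:bal} this gives
\[
\|e_t-e_s\|^2=m+2\int_s^t(e_t-e_r,e(\dot g(r)))\dd r .
\]
The same identity holds on every subinterval. Hence $M=\sup_{s\le r\le r'\le t}\|e_{r'}-e_r\|$ satisfies $M^2\le m+2\delta M$, and so $M\le m^{1/2}+2\delta$. This proves \eqref{eq:holder}.

Now let $\bar v=v-g(t)+g(s)\in\mathcal A(s)$, $d=e(\bar v)-e_s$, and $X=\|e_s+d\|^2-\|e_s\|^2+h$. Testing (b) at time $s$ with $\bar v$ gives $X\ge0$. Testing it with $\frac12(u(s)+\bar v)$ gives $(e_s,d)+\frac14\|d\|^2+h\ge0$, that is, $\|d\|^2\le2X+2h$. Since $e(v)=e_s+d+f$, we obtain from \eqref{eq:bal}
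\begin{align*}
\|e_t\|^2+m-\|e(v)\|^2-h&=-X-\|f\|^2+2\int_s^t(e_r-e_s-d,e(\dot g(r)))\dd r\\
&\le-X+2\delta\big(M+\sqrt{2X}+\sqrt{2h}\big).
\end{align*}
As $2\delta\sqrt{2X}\le X+2\delta^2$, this yields \eqref{eq:waste}.
\end{proof}

\begin{lemma}\label{lem:packing}
Let $s,t,\delta,m$ be as in Lemma \ref{lem:waste}. For every finite family of disjoint balls $B_{r_i}(x_i)\subset\Omega$,
\begin{equation}\label{eq:pack}
\sum\nolimits_i\Dev\big(u(t),\Gamma(t),\Gamma(s);B_{r_i}(x_i)\big)\le C\delta\Big(\delta^2+m+\sum\nolimits_ir_i\Big)^{1/2}.
\end{equation}
In particular, if $\eps\in(0,1]$ and the $i$-th deviation is at least $\eps r_i$ for every $i$, then
\begin{equation}\label{eq:pack2}
\sum\nolimits_ir_i\le C\eps^{-2}\delta\,(\delta+m^{1/2}).
\end{equation}
\end{lemma}

\begin{proof}
In each ball take a competitor $w_i$ for which the expression defining the deviation is nonnegative. By \eqref{eq:upper},
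\[
\HH\big((J_{w_i}\setminus\Gamma(s))\cap B_{r_i}(x_i)\big)\le2\pi r_i+\HH\big((\Gamma(t)\setminus\Gamma(s))\cap B_{r_i}(x_i)\big).
\]
Let $v$ be equal to $w_i$ in the $i$-th ball and to $u(t)$ elsewhere. Then $v\in\mathcal A(t)$ and $h\le m+2\pi\sum_ir_i$. The sum of the above expressions is at most $\|e_t\|^2+m-\|e(v)\|^2-h$. Thus \eqref{eq:pack} follows from \eqref{eq:waste}, and \eqref{eq:pack2} follows by Young's inequality.
\end{proof}

\section{Balls containing little crack}\label{sec:small}

We first show that the elastic energy decays as long as the crack is sparse. It is essential for the iteration in Section \ref{sec:proof} that the estimate contains no additive error.

\begin{lemma}\label{lem:decay}
There are $\theta\in(0,\frac12)$ and $\eta_2>0$ such that every stable configuration $(v,K)$ in $B_1$ with $\HH(K)\le\eta_2$ satisfies
\[
\int_{B_\theta}Q(e(v))\le\theta^{3/2}\int_{B_1}Q(e(v)).
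\]
\end{lemma}

\begin{proof}
By interior estimates, solutions of $\operatorname{div}\C e(z)=0$ in $B_1$ satisfy $\int_{B_\theta}Q(e(z))\le C\theta^2\int_{B_1}Q(e(z))$ for $\theta<\frac12$. Fix $\theta$ with $C\theta^2<\theta^{3/2}$. Suppose that the claim fails along a sequence $(v_k,K_k)$ with $\HH(K_k)\to0$. Let $\lambda_k^2=\int_{B_1}Q(e(v_k))$ and $z_k=v_k/\lambda_k$.

By Remark \ref{rem:ccs} we may assume that $y_k=z_k-z$ tends to zero in $L^2(B_1\setminus\omega_k)$ for some $z\in H^1(B_1;\R^2)$, where $\HH(\partial^*\omega_k)\to0$, and that $e(y_k)\wto0$. Stability with respect to smooth perturbations gives $\operatorname{div}\C e(z)=0$, and $\int_{B_1}Q(e(z))\le1$. We may also assume that $Q(e(y_k))\dd x$ converges weakly$^*$ to a measure $\nu$. To reach a contradiction, it suffices to prove that $\nu(B_\rho)=0$ for some $\rho>\frac12$.

Choose $\rho\in(\frac12,1)$ with $\nu(\partial B_\rho)=0$, and let $\rho_1<\rho_2<\rho_3<\rho$. Let $\zeta$ be a cut-off function which vanishes in $B_{\rho_1}$ and equals one outside $B_{\rho_2}$. Define $\bar y_k=\zeta y_k(1-\chi_{\omega_k\cap B_{\rho_2}})$. Then $\bar y_k=y_k$ outside $B_{\rho_2}$, $\HH(J_{\bar y_k})\to0$, and
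\[
\limsup_k\int_{B_\rho}Q(e(\bar y_k))\le\nu(\overline{B_\rho}\setminus B_{\rho_1}).
\]
We apply Lemma \ref{lem:remove} to $\bar y_k$ in $B_\rho$, with $\vartheta\rho=\rho_3$ and $\eps=\min\{1,\lambda_k^2\}/k$. This gives competitors $w_k$ for $y_k$ in $B_\rho$ with
\[
\HH(J_{w_k}\setminus K_k)\le\frac{\min\{1,\lambda_k^2\}}k,\qquad\limsup_k\int_{B_\rho}Q(e(w_k))\le C\nu(\overline{B_\rho}\setminus B_{\rho_1}).
\]
Testing the stability of $v_k$ with $\lambda_k(z+w_k)$ and expanding the squares, we find
\[
\int_{B_\rho}Q(e(y_k))\le\int_{B_\rho}Q(e(w_k))+\int_{B_\rho}\C e(z):e(w_k-y_k)+\frac1k .
\]
Extend $w_k-y_k$ by zero to $B_1$. By Remark \ref{rem:ccs}, along a subsequence $e(w_k-y_k)\wto e(\psi)$ for some $\psi\in H^1(B_1;\R^2)$. The field $\psi$ is rigid outside $B_\rho$, so we may assume that it vanishes there. Hence the mixed term tends to $\int\C e(z):e(\psi)=0$. We conclude that $\nu(B_\rho)\le C\nu(\overline{B_\rho}\setminus B_{\rho_1})$. Letting $\rho_1\to\rho$ gives $\nu(B_\rho)=0$.
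\end{proof}

\begin{lemma}\label{lem:clear}
There are $\eps_0\in(0,1)$ and $C_0>0$ with the following property. Let $(v,K)$ be a stable configuration in $B_\rho$, let $K_0\subset K$ and $\eps\in[0,\eps_0]$. Suppose that $\HH(K\cap B_\rho)\le\eps_0\rho$ and that
\[
\HH(K_0\cap B_r)\le\eps_0r,\qquad\Dev(v,K,K_0;B_r)\le\eps r\qquad\text{for all }r\le\rho .
\]
Then
\[
\HH\big((K\setminus K_0)\cap B_r\big)\le C_0\big((r/\rho)^{1/2}+\eps\big)\,r\qquad\text{for all }r\le\rho .
\]
\end{lemma}

\begin{proof}
We may assume that $\rho=1$ and $\eta_2\le\eta_1/4$. Let $d_k=\theta^{-k}\HH(K\cap B_{\theta^k})$, and suppose that $d_i\le\eta_2$ for all $i\le k$. Then \eqref{eq:upper} and Lemma \ref{lem:decay} give $\int_{B_{\theta^k}}Q(e(v))\le2\pi\theta^{3k/2}$. Using the competitor of Lemma \ref{lem:remove} in $B_{\theta^k}$, with $\vartheta=\frac12$, in the definition of the deviation, we get
\begin{equation}\label{eq:clear}
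\HH\big((K\setminus K_0)\cap B_{\theta^{k+1}}\big)\le(C\theta^{k/2}+\eps)\theta^k .
\end{equation}
In particular $d_{k+1}\le\eps_0+\theta^{-1}(C\theta^{k/2}+\eps_0)$.

Choose $k_0$ with $C\theta^{k_0/2-1}\le\eta_2/2$. Then choose $\eps_0$ with $\eps_0\theta^{-k_0}\le\eta_2$ and $\eps_0(1+\theta^{-1})\le\eta_2/2$. By assumption $d_k\le\eta_2$ for $k\le k_0$, and by induction this holds for all $k$. Thus \eqref{eq:clear} holds for all $k$, which gives the claim for $r\le\theta$. For $r>\theta$ it is trivial.
\end{proof}

The constant $\eps_0$ is fixed from now on.

\section{Almost flat cracks}\label{sec:flat}

In this section $\Lambda=\R\times\{0\}$ is identified with $\R$, and $H^\pm=\{\pm y_2>0\}$. Since $\C$ is arbitrary, the results apply to any other line after a rotation.

A \emph{flat minimizer} is a field $v$ on $\R^2$ whose restrictions $v^\pm$ to $H^\pm$ are of class $H^1$ on every half-disc, and which satisfies $\mathcal G(v;B)\le\mathcal G(w;B)$ for all balls $B$ and all competitors $w$. We denote by $\phi=v^+-v^-$ the difference of the traces on $\Lambda$, and set $A=\{\phi\ne0\}$. Thus $J_v=A$, and $(v,A)$ is a stable configuration with zero deviation in every ball.

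\subsection{Compactness}

\begin{lemma}\label{lem:comp}
Let $(v_k,K_k)$ be stable configurations in $B_{R_k}$, with $R_k\to\infty$. Suppose that for all $R,h>0$
\begin{equation}\label{eq:comp}
\Dev(v_k,K_k;B_R)\to0,\qquad\HH\big(\{y\in K_k\cap B_R:|y_2|>h\}\big)\to0 .
\end{equation}
Then there are a subsequence, rigid motions $a_k^\pm$ and fields $v^\pm$ such that $v_k-a_k^\pm\to v^\pm$ locally in measure in $H^\pm$, and one of the following alternatives holds.
\begin{itemize}
\item[(i)] The rigid motions $b_k=a_k^+-a_k^-$ diverge, $b_k/|b_k|\to b\neq0$, and $\liminf_k\HH(K_k\cap O)\ge\HH(\Lambda\cap O)$ for all bounded open sets $O$.
\item[(ii)] $a_k^+=a_k^-$, the field $v$ given by $v^\pm$ in $H^\pm$ is a flat minimizer, $e(v_k)\to e(v)$ in $L^2_{\rm loc}$, and $\HH\mres K_k\overset*\wto\HH\mres A$.
\end{itemize}
\end{lemma}

\begin{proof}
\step{Step I (Convergence on both sides).} By \eqref{eq:upper}, elastic energies and lengths are locally bounded. Choose $h_k\to0$ so slowly that the second limit in \eqref{eq:comp} holds with $h=h_k$ for every $R$. For integers $R$, apply Theorem \ref{th:ccs} and Remark \ref{rem:ccs} on the squares $(-R,R)\times(h_k,h_k+2R)$ and on their reflections in $\Lambda$, after a vertical translation by $h_k$. The rigid motions obtained for different $R$ differ by bounded amounts, so those for $R=1$ can be used for all $R$.

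A diagonal argument now gives $a_k^\pm$ and fields $v^\pm$, of class $H^1$ on all half-discs, with the following property. For every $R$ there are sets $\omega_k$ with $|\omega_k|+\HH(\partial^*\omega_k)\to0$ and
\begin{equation}\label{eq:L2}
\int_{(B_R\cap\{\pm y_2>h_k\})\setminus\omega_k}|v_k-a_k^\pm-v^\pm|^2\to0 .
\end{equation}
If $b_k$ is unbounded, we may assume that $|b_k|\to\infty$ and $b_k/|b_k|\to b$. Then $(v_k-a_k^-)/|b_k|\to b\chi_{H^+}$ locally in measure. A nonzero rigid motion has at most one zero, so Theorem \ref{th:lsc} gives (i). Otherwise we may assume that $b_k$ converges. We absorb the limit into $v^+$, subtract $a_k^-$ from $v_k$, and are reduced to the case $a_k^\pm=0$.

\step{Step II (Minimality).} Let $w$ be a competitor for $v$ in $B_R$, extended by $v$, and let $R'>R$. Let $\zeta\in C_c^\infty(B_{R'};[0,1])$ be equal to one in $B_R$. With $\omega_k$ as in \eqref{eq:L2} for a larger radius, set
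\[
E_k=\big(\omega_k\cup\{|y_2|\le h_k\}\big)\cap(B_{R'}\setminus B_R),\qquad w_k=(1-\chi_{E_k})\big(\zeta w+(1-\zeta)v_k\big).
\]
Intersection with a ball does not increase the perimeter, so $\HH(\partial^*E_k)\le4(R'-R)+o(1)$. In $B_{R'}\setminus B_R$ the function $w_k$ jumps only on $\partial^*E_k$ and on $K_k\cap\{|y_2|>h_k\}$. By \eqref{eq:L2} and convexity,
\[
\int_{B_{R'}\setminus B_R}Q(e(w_k))\le\int_{B_{R'}\setminus B_R}\big(Q(e(v))+Q(e(v_k))\big)+o(1).
\]
We use $w_k$ as a competitor in $B_{R'+1}$ and apply \eqref{eq:comp}. Letting first $k\to\infty$ and then $R'\to R$, we obtain
\[
\limsup_k\Big(\int_{B_R}Q(e(v_k))+\HH(K_k\cap B_R)\Big)\le\mathcal G(w;B_R).
\]
By Theorem \ref{th:lsc}, $v$ is a flat minimizer. The choice $w=v$ shows that both terms converge for every $R$. Together with the lower semicontinuity on open sets, this gives the convergences in (ii).
\end{proof}

\subsection{Flat minimizers}

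\begin{lemma}\label{lem:growth}
For every flat minimizer there are skew-symmetric matrices $M^\pm$ such that
\begin{equation}\label{eq:growth}
|v^\pm(y)-v^\pm(y')-M^\pm(y-y')|\le C|y-y'|^{1/2}\qquad\text{for }y,y'\in\overline{H^\pm}.
\end{equation}
In particular $\phi$ is continuous. If $M^+\neq M^-$, then $\Lambda\setminus A$ is bounded.
\end{lemma}

\begin{proof}
Let $y\in\overline{H^+}$. By \eqref{eq:upper} and the Korn--Poincar\'e inequality there is a rigid motion $a_{y,r}$ such that the mean of $|v^+-a_{y,r}|^2$ over $B_r(y)\cap H^+$ is at most $Cr$. It follows that $|\nabla a_{y,r}-\nabla a_{y,2r}|\le Cr^{-1/2}$. Hence $\nabla a_{y,r}$ converges as $r\to\infty$ to a matrix $M^+$, which does not depend on $y$, and $|\nabla a_{y,r}-M^+|\le Cr^{-1/2}$. The mean oscillation of $v^+-M^+(\cdot)$ on $B_r(y)\cap H^+$ is therefore at most $Cr^{1/2}$, and Campanato's theorem gives \eqref{eq:growth}. The same argument applies to $v^-$. If $M^+\ne M^-$, then $|\phi|$ grows linearly at infinity.
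\end{proof}

We next eliminate the elastic field in favour of a harmonic one. For a symmetric positive definite matrix $L$ we write $|a|_L^2=La\cdot a$, and $|\nabla\Phi|_L^2=\sum_j|\partial_j\Phi|_L^2$.

\begin{lemma}\label{lem:harm}
There is a symmetric positive definite matrix $L\in\R^{2\times2}$, depending only on $\C$, with the following property. Let $v$ be a flat minimizer with $|v(y)|\le C|y|^{1/2}$, and let $\Phi:H^+\to\R^2$ be the Poisson extension of $\phi$. Then $|\Phi(y)|\le C|y|^{1/2}$, and $\Phi$ minimizes
\[
\mathcal F(\Phi;r)=\int_{B_r\cap H^+}|\nabla\Phi|_L^2+\big|\{\Phi(\cdot,0)\ne0\}\cap(-r,r)\big|
\]
for every $r$, among the $H^1$ functions with the same trace on $\partial^+B_r:=\partial B_r\cap H^+$.
\end{lemma}

\begin{proof}
Let $\psi\in H^{1/2}(\R;\R^2)$ have compact support, and let $w_0\in H^1(\R^2\setminus\Lambda;\R^2)$ be a compactly supported field with jump $\psi$. Let $w_\psi=w_0+z$, where $z$ minimizes $\int Q(e(w_0)+e(z))$ among the fields with $\nabla z\in L^2(\R^2)$. We can take $z$ to be the convolution of $\C e(w_0)$ with a kernel which is smooth away from the origin and homogeneous of degree $-1$, obtained from the gradient of the fundamental solution. Hence
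\begin{equation}\label{eq:far}
|w_\psi(y)|+|y|\,|\nabla w_\psi(y)|=O(|y|^{-1})\qquad\text{as }|y|\to\infty .
\end{equation}
The Fourier transform of $e(w_0)$ is $ik\odot\hat w_0(k)-\hat\psi(k_1)\odot e_2$, where $\odot$ is the symmetrized tensor product. We minimize frequency by frequency. Let $Q_k(b)=\min_{a}Q(k\odot a-b\odot e_2)$. This is a quadratic form with real coefficients, invariant under multiplication of $k$ by nonzero scalars, and we extend it to a Hermitian form. The substitution $k=(\xi,m\xi)$ gives
\begin{gather*}
\int Q(e(w_\psi))=\frac1{4\pi^2}\int Q_k(\hat\psi(k_1))\dd k=\frac1{2\pi}\int|\xi|\,|\hat\psi(\xi)|_L^2\dd\xi=:\mathcal B(\psi,\psi),\\
\text{where}\quad|b|_L^2:=\frac1{2\pi}\int_\R Q_{(1,m)}(b)\dd m .
\end{gather*}
The last integral is finite, as the choice $a=b/m$ shows. It is positive for $b\ne0$, because $Q_{(1,m)}(b)=0$ implies $b\cdot(-m,1)=0$. Note that $\mathcal B(\psi,\psi)$ is also the minimum of $\int_{H^+}|\nabla\Psi|_L^2$ over the functions $\Psi$ with trace $\psi$, and that the minimum is attained by the Poisson extension.

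Let $\zeta_R=\zeta(\cdot/R)$ for a smooth cut-off function $\zeta$ which equals one in $B_1$ and vanishes outside $B_2$. By polarization, $\int\C e(w_\psi):e(\zeta_Rv)=2\mathcal B(\psi,\zeta_R\phi)$. By \eqref{eq:upper}, \eqref{eq:far} and the growth of $v$,
\begin{multline*}
\int\C e(v):e(\zeta_Rw_\psi)-\int\C e(w_\psi):e(\zeta_Rv)\\
=\int\C e(v):(\nabla\zeta_R\odot w_\psi)-\int\C e(w_\psi):(\nabla\zeta_R\odot v)=O(R^{-1/2}).
\end{multline*}
The Poisson extension of $(1-\zeta_R)\phi$ vanishes on $(-R,R)$ and tends to zero in $C^1$ on bounded sets. Hence $\Phi$ is of class $H^1$ on half-discs. Moreover, if $\Psi\in H^1(H^+;\R^2)$ has bounded support and trace $\psi$, then $\mathcal B(\psi,\zeta_R\phi)\to\int_{H^+}L\nabla\Phi:\nabla\Psi$.

We now compare $v$ with $v+\zeta_Rw_\psi$ and let $R\to\infty$. This gives
\[
0\le2\int_{H^+}L\nabla\Phi:\nabla\Psi+\mathcal B(\psi,\psi)+\int_\R\big(\chi_{\{\phi+\psi\ne0\}}-\chi_{\{\phi\ne0\}}\big).
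\]
Since $\mathcal B(\psi,\psi)\le\int_{H^+}|\nabla\Psi|_L^2$, the minimality follows. The bound on $\Phi$ follows from $|\phi(y_1)|\le C|y_1|^{1/2}$.
\end{proof}

We call $z\in\Lambda$ a \emph{front point} of a flat minimizer if
\[
\phi(z)=0\qquad\text{and}\qquad|A\cap(z-r,z+r)|\ge\eps_0r\quad\text{for all }r>0 .
\]

\begin{proposition}\label{prop:class}
Let $v$ be a flat minimizer and let $0$ be a front point.
\begin{itemize}
\item[(i)] Either $\Lambda\setminus A$ is bounded, or $v$ is, up to a rigid motion, a minimizing tip with direction $e_1$ or $-e_1$.
\item[(ii)] Every sequence $r_k\to0$ has a subsequence along which $A/r_k$ converges locally in measure to $(-\infty,0)$ or to $(0,\infty)$.
\item[(iii)] There is no other front point in a neighborhood of $0$.
\end{itemize}
\end{proposition}

\begin{proof}
Subtracting a rigid motion, we may assume that $v^\pm(0)=0$ and $M^-=0$.

\step{Step I (Rescalings).} Suppose that $r_k\to0$, or that $M^+=0$ and $r_k>0$ is arbitrary. By \eqref{eq:growth}, a subsequence of $v_{0,r_k}$ converges locally uniformly on $\overline{H^+}$ and on $\overline{H^-}$ to a field $v_\infty$ with $|v_\infty(y)|\le C|y|^{1/2}$. We are therefore in case (ii) of Lemma \ref{lem:comp}. So $v_\infty$ is a flat minimizer, and $A/r_k$ converges locally in measure to its crack $A_\infty$. Limits of front points of $v_{0,r_k}$ are front points of $v_\infty$. In particular, $0$ is one.

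\step{Step II (Monotonicity).} To prove (i) we may assume $M^+=0$, by Lemma \ref{lem:growth}. Let $\Phi$ be as in Lemma \ref{lem:harm}, and define
\[
W(r)=\frac{\mathcal F(\Phi;r)}r-\frac1{2r^2}\int_{\partial^+B_r}|\Phi|_L^2 .
\]
Comparing $\Phi$ with the $\frac12$-homogeneous extension of its trace on $\partial^+B_r$, we find for a.e.\ $r$
\[
\mathcal F(\Phi;r)\le r\frac{\mathrm d}{\mathrm dr}\mathcal F(\Phi;r)-r\int_{\partial^+B_r}\Big(|\partial_r\Phi|_L^2-\frac{|\Phi|_L^2}{4r^2}\Big).
\]
Differentiating the boundary term in $W$, we deduce
\begin{equation}\label{eq:weiss}
W'(r)\ge\frac1r\int_{\partial^+B_r}\Big|\partial_r\Phi-\frac\Phi{2r}\Big|_L^2 .
\end{equation}
The variations $(1+\tau\zeta)\Phi$, with $\zeta$ a cut-off function, do not change the second term of $\mathcal F$. They give Caccioppoli's inequality, which shows that $W$ is bounded. They also give $\int_{B_r\cap H^+}|\nabla\Phi|^2_L=\int_{\partial^+B_r}L\Phi\cdot\partial_r\Phi$ for a.e.\ $r$, and so
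\begin{equation}\label{eq:weiss2}
W(r)=\frac{|A\cap(-r,r)|}r+\frac1r\int_{\partial^+B_r}L\Phi\cdot\Big(\partial_r\Phi-\frac\Phi{2r}\Big).
\end{equation}

\step{Step III (Homogeneity).} Let $r_k\to0$ or $r_k\to\infty$, and let $v_\infty$ be as in Step I. The functions $\Phi_{0,r_k}$ converge locally uniformly to the Poisson extension $\Phi_\infty$ associated with $v_\infty$. Since $W$ is monotone and bounded, \eqref{eq:weiss} shows that $\Phi_\infty$ is $\frac12$-homogeneous. Hence $A_\infty$ is a cone, and it is not empty because $0$ is a front point.

On $A_\infty$ the minimality of $\Phi_\infty$ gives $\partial_2\Phi_\infty=0$. No nonzero $\frac12$-homogeneous harmonic function on $H^+$ satisfies this condition on both half-lines. Thus $A_\infty$ is a half-line. We average \eqref{eq:weiss2} over $(r_k,2r_k)$. By \eqref{eq:weiss} and the Cauchy--Schwarz inequality the last term tends to zero, and we obtain $W(0+)=W(\infty)=1$.

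Therefore $W$ is constant and $\Phi$ is homogeneous. Consequently $\phi$ is homogeneous and $A$ is a half-line. For every $r>0$ the field $v-v_{0,r}$ has no jump, solves $\operatorname{div}\C e(\cdot)=0$ in $\R^2$, and is bounded by $C|y|^{1/2}$. It thus vanishes, and (i) is proved.

\step{Step IV (Conclusion).} Let $r_k\to0$. The limit $v_\infty$ of Step I grows at most like $|y|^{1/2}$, so both of its matrices $M^\pm$ vanish. Steps II and III show that it is a minimizing tip, which gives (ii). If $z_k\to0$ were nonzero front points, then for $r_k=|z_k|$ the limit would have a front point at $1$ or at $-1$. But at these points either the jump of $v_\infty$ is nonzero, or there is no crack nearby. This proves (iii).
\end{proof}

\subsection{Points which are about to be broken}

We first show that the limiting jump vanishes at limits of unbroken points.

\begin{lemma}\label{lem:closed}
There is $\eta_3>0$ with the following property. In the situation of Lemma \ref{lem:comp}, let $x_k\to z\in\Lambda$. Suppose that $K_k$ has density zero at $x_k$, and that
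\[
\HH\big(\{y\in K_k\cap B_r(x_k):|(y-x_k)\cdot e_2|>r/4\}\big)\le\eta_3r\qquad\text{for all }r\le1 .
\]
Then $b(z)=0$ in case (i), and $\phi(z)=0$ in case (ii).
\end{lemma}

\begin{proof}
For $r\le\frac12$ consider the discs $D^\pm_r=B_{r/2}(x_k\pm re_2)$. We say that a rigid motion $a$ \emph{fits} on $D_r^\pm$ if $|v_k-a|\le C_1\sqrt r$ on at least nine tenths of this disc. We use Theorem \ref{th:ccs}, the Korn--Poincar\'e inequality, \eqref{eq:upper} and Chebyshev's inequality. For $\eta_3$ small and $C_1$ large, they provide rigid motions $a_{k,r}^\pm$ which fit on $D_r^\pm$. Since $K_k$ has density zero at $x_k$, for $r$ small depending on $k$ they can be applied on $B_{2r}(x_k)$. They then give a single rigid motion which fits on both discs.

If $r'\in[\frac9{10}r,r]$, then rigid motions fitting on $D_r^+$ and on $D_{r'}^+$ differ by at most $2C_1\sqrt r$ on half of $D_r^+$. Hence they differ by at most $C\sqrt r$ on $B_{2r}(x_k)$. The same holds on the other side. Summing over the radii $(\frac9{10})^ir$, we obtain
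\begin{equation}\label{eq:closed}
|a^+_{k,r}(x_k)-a^-_{k,r}(x_k)|\le C\sqrt r\qquad\text{for all }r\le\tfrac12 .
\end{equation}
Fix $r$. Since $v_k-a_k^\pm\to v^\pm$ in measure, the rigid motions $a_{k,r}^\pm-a_k^\pm$ are bounded. In case (i), \eqref{eq:closed} shows that $b_k(x_k)$ is bounded, and so $b(z)=0$.

In case (ii), a subsequence of $a_{k,r}^\pm-a_k^\pm$ converges to rigid motions $a_r^\pm$. These satisfy $|a_r^+(z)-a_r^-(z)|\le C\sqrt r$, and $|v^\pm-a_r^\pm|\le C_1\sqrt r$ on nine tenths of $B_{r/2}(z\pm re_2)$. By the continuity of $v^\pm$ we get $a_r^\pm(z)\to v^\pm(z)$ as $r\to0$. Hence $\phi(z)=0$.
\end{proof}

\begin{lemma}\label{lem:count}
For every $\beta\in(0,1)$ there are $\eta>0$ and $C_\beta>0$ with the following property. Let $0<r_*\le\rho$, let $\nu$ be a unit vector, and let $X\subset\R^2$. Let $(v,K)$ be a stable configuration in an open set containing $B_\rho(x)$ for all $x\in X$. Suppose that for every $x\in X$
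\begin{itemize}
\item[(i)] $\Dev(v,K;B_r(x))\le\eta r$ for all $r\le\rho$;
\item[(ii)] $\HH(\{y\in K\cap B_r(x):|(y-x)\cdot\nu|>\eta r\})\le\eta r$ for all $r\le\rho$;
\item[(iii)] $K$ has density zero at $x$;
\item[(iv)] $\HH(K\cap B_r(x))\ge\eps_0r$ for all $r\in[r_*,\rho]$.
\end{itemize}
Then, for every $x\in X$, the set $X\cap B_{2\rho}(x)$ can be covered by at most $C_\beta(\rho/r_*)^\beta$ balls of radius $r_*$.
\end{lemma}

\begin{proof}
We claim that the following holds if $\eta$ is small enough. Whenever $x\in X$ and $r_*/\eta\le r\le\eta\rho$, there is $\vartheta\in[\eta,\frac12]$ such that $X\cap B_r(x)$ is covered by at most $\vartheta^{-\beta}$ balls of radius $\vartheta r$ centered in $X$.

Otherwise we find counterexamples with $\eta_k\to0$, which we rescale so that $x=0$ and $r=1$. We may assume that the vectors $\nu_k$ converge, and we choose coordinates in which the limit is $e_2$. By (i) and (ii), Lemma \ref{lem:comp} applies. We may also assume that the closures of $X_k\cap B_1$ converge in the Hausdorff distance to a compact set $Z$. By (ii) and (iv), $Z\subset\Lambda$.

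We now use Lemma \ref{lem:closed}. In case (i) of Lemma \ref{lem:comp}, $Z$ is contained in the zero set of $b$. In case (ii), $Z$ consists of front points, by (iv), and these are isolated by Proposition \ref{prop:class}. In both cases $Z$ is finite. Choose $\vartheta\le\frac12$ with $\#Z\le\vartheta^{-\beta}$. For large $k$ we have $\eta_k\le\vartheta$, and $X_k\cap B_1$ is covered by $\#Z$ balls of radius $\vartheta$ centered in $X_k$. This contradiction proves the claim.

If $r_*>\eta\rho$, the lemma is trivial. Otherwise cover $X\cap B_{2\rho}(x)$ by $C(\eta)$ balls of radius $\eta\rho$ centered in $X$. Apply the claim repeatedly to every ball of radius at least $r_*/\eta$. The sum of the $\beta$-th powers of the radii does not increase. We end with balls whose radii lie in $[r_*,r_*/\eta)$, so their number is at most $C(\eta)(\rho/r_*)^\beta$. Each of them is covered by $C(\eta)$ balls of radius $r_*$.
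\end{proof}

\section{Proof of the main result}\label{sec:proof}

We call $x\in\Gamma_c$ \emph{typical} if
\begin{itemize}
\item $\HH\mres\Gamma_{x,r}$ converges weakly$^*$ to the length measure on a line as $r\to0$;
\item $\Gamma(t)$ has density zero at $x$ for every $t<t_x$;
\item $t_x<T$, and $\ell$ has a finite derivative at $t_x$.
\end{itemize}
Almost every point of $\Gamma_c$ is typical. The first property is rectifiability. The second holds because each of the countably many sets $\Gamma(t)$, $t\in D$, has density zero at almost every point outside it. The third holds because, by \eqref{eq:clock}, a Lebesgue null set of fracture times corresponds to an $\HH$-null subset of $\Gamma_c$. In this section constants may depend on $T$ and $\ell(T)$.

\subsection{The time needed to break a small ball}

\begin{proposition}\label{prop:key}
For $\HH$-a.e.\ $x\in\Gamma_c$,
\begin{equation}\label{eq:key}
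\HH\big(\Gamma(t_x-r^{7/10})\cap B_r(x)\big)=o(r)\qquad\text{as }r\to0 .
\end{equation}
\end{proposition}

\begin{proof}
\step{Step I (The induction).} Let $\beta=1/200$, and let $\eta$ be given by Lemma \ref{lem:count}. The set of typical points is a countable union of Borel sets $F$ of the following kind. There are a unit vector $\nu$ and $r_0>0$ such that, for all $x\in F$ and $r\le r_0$, we have $B_r(x)\subset\Omega$ and
\begin{equation}\label{eq:F}
\HH(\Gamma\cap B_r(x))\le3r,\qquad\HH\big(\{y\in\Gamma\cap B_r(x):|(y-x)\cdot\nu|>\eta r\}\big)\le\eta r .
\end{equation}
Fix such a set $F$ and a number $0<\kappa\le\frac12\min\{\eta,\eps_0\}$. It suffices to show that the upper limit of $r^{-1}\HH(\Gamma(t_x-r^{7/10})\cap B_r(x))$ is at most $\kappa$ for a.e.\ $x\in F$.

Given an integer $n_0\ge12$ and a radius $\rho_0\le r_0/5$, define
\begin{gather*}
n_{j+1}=\lfloor4n_j/3\rfloor,\qquad\delta_j=2^{-n_j},\qquad\rho_{j+1}=\frac{\delta_{j+1}}{\delta_j}\,\delta_j^{2\beta}\rho_j,\\
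\kappa_0=\kappa/2,\qquad\kappa_{j+1}=\kappa_j+2C_0\delta_j^{\beta/2}.
\end{gather*}
Note that $\delta_j^{4/3}\le\delta_{j+1}\le\delta_j^{5/4}$. We take $n_0$ so large that $\delta_0^\beta\le\kappa$ and $\kappa_j\le\kappa$ for all $j$. Let $t_j(x)$ be the largest multiple of $\delta_j$ which is strictly smaller than $t_x$. Let $F_j$ be the set of those $x\in F$ which satisfy, for all $i\le j$,
\begin{equation}\label{eq:P}
\HH\big(\Gamma(t_i(x))\cap B_r(x)\big)\le\kappa_ir\qquad\text{for all }r\le\rho_i .
\end{equation}
Since $\Gamma(t_0(x))$ has density zero at $x$, we can choose $\rho_0$ so small that $\HH(F\setminus F_0)\le\delta_0$. In Steps II--IV we prove that
\begin{equation}\label{eq:loss}
\HH(F_j\setminus F_{j+1})\le C\delta_j^{\beta/2},
\end{equation}
with $C$ independent of $j$, $n_0$ and $\rho_0$.

Fix $j$, and write $\delta=\delta_j$, $\delta'=\delta_{j+1}$ and $\rho=\rho_j$. For a multiple $t\in[0,T)$ of $\delta'$, let $s\le t$ be the largest multiple of $\delta$ not exceeding $t$. Set $m_s=\ell(\min\{s+\delta,T\})-\ell(s)$ and $F^t=\{x\in F_j:t_{j+1}(x)=t\}$. For $x\in F^t$ we have $t_j(x)=s$ and $t<t_x$. Each $s$ corresponds to at most $\delta/\delta'\le\delta^{-1/3}$ values of $t$, and
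\begin{equation}\label{eq:sums}
\sum\nolimits_sm_s\le C,\qquad\sum\nolimits_s(\delta+m_s^{1/2})\le C\delta^{-1/2}.
\end{equation}

\step{Step II (Points where almost minimality fails).} Let $Y^t$ be the set of those $x\in F^t$ for which
\[
\Dev\big(u(t),\Gamma(t),\Gamma(s);B_r(x)\big)>\delta^\beta r\qquad\text{for some }r\le\rho .
\]
By Vitali's covering lemma there are disjoint balls $B_{r_i}(x_i)$ of this kind such that the balls $B_{5r_i}(x_i)$ cover $Y^t$. By \eqref{eq:F} and \eqref{eq:pack2}, $\HH(Y^t)\le15\sum_ir_i\le C\delta^{1-2\beta}(\delta+m_s^{1/2})$. Hence \eqref{eq:sums} gives
\[
\sum\nolimits_t\HH(Y^t)\le C\delta^{-1/3}\,\delta^{1-2\beta}\,\delta^{-1/2}=C\delta^{1/6-2\beta}\le C\delta^{\beta/2}.
\]

\step{Step III (Points close to a front).} Let $r_*=(\delta'/\delta)\delta^\beta\rho$. Let $X^t$ be the set of those $x\in F^t\setminus Y^t$ for which
\[
\HH(\Gamma(t)\cap B_r(x))>\eps_0r\qquad\text{for all }r\in[r_*,\rho].
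\]
The configuration $(u(t),\Gamma(t))$ and the set $X^t$ satisfy the hypotheses of Lemma \ref{lem:count}. Indeed, (i) follows from \eqref{eq:dev} and \eqref{eq:P}, because $\delta^\beta+\kappa_j\le\eta$. Property (ii) is \eqref{eq:F}, and (iii) holds since $t<t_x$.

For $x\in X^t$ the ball $B_\rho(x)$ contains a part of $\Gamma(t)\setminus\Gamma(s)$ of length at least $(\eps_0-\kappa)\rho\ge\eps_0\rho/2$. A maximal disjoint family of such balls therefore has at most $Cm_s/\rho$ elements, and the doubled balls cover $X^t$. By Lemma \ref{lem:count} and \eqref{eq:F},
\[
\HH(X^t)\le C\,\frac{m_s}\rho\Big(\frac\rho{r_*}\Big)^\beta r_*=Cm_s\Big(\frac{\delta'}\delta\,\delta^\beta\Big)^{1-\beta}.
\]
Summing over $t$ and using \eqref{eq:sums}, we get
\[
\sum\nolimits_t\HH(X^t)\le C\Big(\frac\delta{\delta'}\Big)^\beta\delta^{\beta(1-\beta)}\le C\delta^{\beta(2/3-\beta)}\le C\delta^{\beta/2}.
\]

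\step{Step IV (The remaining points).} Let $x\in F^t\setminus(X^t\cup Y^t)$. Then $\HH(\Gamma(t)\cap B_{\bar r}(x))\le\eps_0\bar r$ for some $\bar r\in[r_*,\rho]$. We apply Lemma \ref{lem:clear} in $B_{\bar r}(x)$, with $K_0=\Gamma(s)$ and $\eps=\delta^\beta$. For $r\le\rho_{j+1}=\delta^\beta r_*$ it gives
\[
\HH(\Gamma(t)\cap B_r(x))\le\kappa_jr+C_0(\delta^{\beta/2}+\delta^\beta)r\le\kappa_{j+1}r .
\]
Thus $x\in F_{j+1}$, and \eqref{eq:loss} is proved.

\step{Step V (Conclusion).} Since $n_{i+1}\ge\frac54n_i$, we have $\sum_{i<j}n_i\le4n_j$. Hence
\[
\rho_j\ge\rho_0\,\delta_j^{1+8\beta}=\rho_0\,\delta_j^{26/25}.
\]
Let $x\in\bigcap_jF_j$, let $r$ be small, and choose $j$ with $\rho_{j+1}<r\le\rho_j$. Then
\[
\delta_j\le\delta_{j+1}^{3/4}\le(r/\rho_0)^{75/104}\le r^{7/10}.
\]
So $t_x-r^{7/10}\le t_j(x)$, and \eqref{eq:P} gives $\HH(\Gamma(t_x-r^{7/10})\cap B_r(x))\le\kappa r$. By \eqref{eq:loss}, the length of $F\setminus\bigcap_jF_j$ is at most $\delta_0+C\sum_j\delta_j^{\beta/2}$. This tends to zero as $n_0\to\infty$, which concludes the proof.
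\end{proof}

We can now localize the energy balance to a single ball, at all relevant times.

\begin{corollary}\label{cor:min}
If $x$ is typical and satisfies \eqref{eq:key}, then
\[
\sup_{|t-t_x|\le r^{7/10}}\Dev\big(u(t),\Gamma(t);B_r(x)\big)=o(r)\qquad\text{as }r\to0 .
\]
\end{corollary}

\begin{proof}
We apply \eqref{eq:pack} to the ball $B_r(x)$, with $s=t_x-r^{7/10}$ and $\delta=2r^{7/10}$. Since $\ell$ is differentiable at $t_x$, we have $m=O(r^{7/10})$. The deviation relative to $\Gamma(s)$ is therefore $O(r^{21/20})$, uniformly in $t$. We conclude by \eqref{eq:dev} and \eqref{eq:key}.
\end{proof}

Consequently, Lemma \ref{lem:comp} applies at such a point to the rescalings of $(u(t_k),\Gamma(t_k))$ by $r_k$, whenever $r_k\to0$ and $t_k=t_x+O(r_k)$. Here $\Lambda$ is the tangent line of $\Gamma$ at $x$. In case (i) of that lemma, the rescaled cracks converge to the whole line.

\subsection{Differentiability of the fracture time}

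Up to a null set, $\Gamma$ is covered by countably many embedded $C^1$ arcs. Let $q$ be the arc-length parametrization of one of them, and define $f(\tau)=t_{q(\tau)}$ on $E=q^{-1}(\Gamma_c)$.

\begin{proposition}\label{prop:diff}
The function $f$ is approximately differentiable at almost every point of $E$, and $|f'|\ge1$ a.e.
\end{proposition}

\begin{proof}
Let $\tau_0$ be a density point of $E$ such that $x=q(\tau_0)$ is typical and satisfies \eqref{eq:key}. The symmetric difference of $\Gamma$ and the arc then has density zero at $x$. We identify $\Lambda$ with $\R$ by means of $q'(\tau_0)$, and set
\[
E_r=\{\tau:\ \tau_0+r\tau\in E,\ f(\tau_0+r\tau)\le t_x\}.
\]
By \eqref{eq:sandwich} and the continuity of $\ell$ at $t_x$, the measures $\HH\mres\Gamma(t_x)_{x,r}$ and $\HH\mres E_r$ have the same weak$^*$ limits as $r\to0$. If such a limit is of the form $\HH\mres A$, then $E_r\to A$ locally in measure. We claim that
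\begin{equation}\label{eq:four}
\text{as $r\to0$, the sets $E_r$ converge to one of }\ \emptyset,\ \R,\ (-\infty,0),\ (0,\infty).
\end{equation}

\step{Step I (Possible limits).} Suppose that $\HH(\Gamma(t_x)\cap B_\rho(x))\le\eps_0\rho$ for arbitrarily small $\rho$. By Corollary \ref{cor:min} we can apply Lemma \ref{lem:clear} with $K_0=\emptyset$ and with $\eps$ as small as we wish. It shows that $E_r\to\emptyset$. We may therefore assume that
\begin{equation}\label{eq:dense}
\HH(\Gamma(t_x)\cap B_r(x))>\eps_0r\qquad\text{for all small }r .
\end{equation}
Given $r_k\to0$, we apply Lemma \ref{lem:comp} at the times $t_x-r_k^2$. The corresponding cracks differ from $\Gamma(t_x)$ by a length $O(r_k^2)$, and they have density zero at $x$. In case (i), a subsequence of $E_{r_k}$ converges to $\R$. In case (ii), it converges to the crack $A$ of a flat minimizer. By Lemma \ref{lem:closed} and \eqref{eq:dense}, $0$ is a front point of this minimizer.

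By Proposition \ref{prop:class}(i), every limit of the sets $E_r$ thus either has bounded complement or is a half-line with endpoint $0$. Moreover, if case (ii) occurs for some sequence, then Proposition \ref{prop:class}(ii) and a diagonal argument show that such a half-line is a limit of the sets $E_r$. So either $E_r\to\R$, or one of the two half-lines is a limit.

\step{Step II (Uniqueness of the limit).} Suppose, for instance, that $E_{R_k}\to(-\infty,0)$ for some $R_k\to0$. Let
\[
d(r)=\big|\big(E_r\triangle(-\infty,0)\big)\cap(-1,1)\big| .
\]
The function $d$ is continuous, $rd(r)$ is nondecreasing, and $d(R_k)\to0$. Assume that $\limsup_{r\to0}d(r)>\eps$ for some $\eps\in(0,1)$. For large $k$ let $r_k$ be the largest $r<R_k$ with $d(r)=\eps$. Then $d\le\eps$ on $[r_k,R_k]$, and $R_k/r_k\to\infty$. A limit $A$ of the sets $E_{r_k}$ satisfies
\[
\big|\big(A\triangle(-\infty,0)\big)\cap(-R,R)\big|\le\eps R\qquad\text{for all }R\ge1,
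\]
with equality for $R=1$. The inequality excludes that $A$ has bounded complement. The equality excludes both half-lines. This contradicts Step I, and \eqref{eq:four} is proved.

\step{Step III (Conclusion).} By \eqref{eq:four}, one of the sets $\{f\le f(\tau_0)\}$ and $\{f>f(\tau_0)\}$ has density one to the right of $\tau_0$. So either the upper right approximate derivate of $f$ at $\tau_0$ is nonpositive, or the lower one is nonnegative. By Theorem \ref{th:DK}, $f$ is approximately differentiable a.e.\ in $E$.

Finally, \eqref{eq:clock} gives $|\{\tau\in E:|f(\tau)-f(\tau_0)|\le\eps r\}|\le2\eps r$. If $|f'(\tau_0)|<\eps<1$, the left-hand side would be at least $2r-o(r)$. Hence $|f'(\tau_0)|\ge1$.
\end{proof}

\subsection{Identification of the blow-up}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $x=q(\tau_0)$ be as in the previous proof, with $f$ approximately differentiable at $\tau_0$. Define $n$ and $V\in(0,1]$ by $Vn=q'(\tau_0)/f'(\tau_0)$. Then (i) follows from \eqref{eq:sandwich} and the definition of the approximate derivative.

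\step{Proof of (ii).} Fix $s$ and apply Lemma \ref{lem:comp} at the times $t_x+r_ks$. By (i) we are in the second alternative, and the crack $A$ of the limit coincides a.e.\ with $K_n+sVn$. Since $\phi$ is continuous, it vanishes on the closure of the complementary half-line. Hence $sVn$ is a front point. By Proposition \ref{prop:class}(i) the limit is, up to a rigid motion, of the form $U_s(\cdot-sVn)$ for a minimizing tip $U_s$ with direction $n$.

We fix a subsequence along which this convergence holds for $s=0$, and set $U=U_0$. For any other $s$, let $U_s$ be obtained along a further subsequence. By \eqref{eq:holder} and the differentiability of $\ell$ at $t_x$, we have $\|e_{t_x+r_ks}-e_{t_x}\|^2=O(r_k)$. After rescaling, this yields
\[
\int_{\R^2}|e(U_s)(\cdot-sVn)-e(U)|^2<\infty .
\]
By homogeneity, $\int_{B_1}|e(U_s)(\cdot-sVn/R)-e(U)|^2=O(1/R)$. Letting $R\to\infty$ gives $e(U_s)=e(U)$. As $\R^2\setminus K_n$ is connected and both fields are homogeneous, $U_s=U$. Thus no further subsequence is needed.

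\step{Proof of (iii).} Let $a\in\R^2$, and let $\xi(y)=\zeta(|y|)a$, where $\zeta$ is smooth, has compact support, and equals one near $0$. Since $\nabla U\in L^2_{\rm loc}$, the fields $U\circ(\mathrm{id}+\tau\xi)^{-1}$ are competitors for small $\tau$. The derivative of their energy at $\tau=0$ vanishes, that is,
\[
\int_{\R^2}\Big(Q(e(U))\operatorname{div}\xi-\C e(U):(\nabla U\,\nabla\xi)\Big)+\int_{K_n}n\cdot\partial_n\xi\dd\HH=0 .
\]
By homogeneity the first integral equals $\mathbf J(U)\cdot a\int_0^\infty\zeta'=-\mathbf J(U)\cdot a$. The second one equals $n\cdot a$. Hence $\mathbf J(U)=n$.

\step{Proof of (iv).} A field which is of class $H^1_{\rm loc}$ outside a closed set of finite length, and has square integrable strain, belongs to $GSBD^2$ with jump set contained in that set, as one sees by slicing. Hence $(U,K_n)$ is a global minimizer in the sense of \cite{LLN}, where the energy is normalized by halving the Lam\'e constants. By \cite[Theorem 1]{LLN}, a global minimizer with nonempty connected crack is a line, a triple junction, or the critical opening mode with either sign, up to rigid motions of the displacement. Therefore $U=\pm U_n^I$.

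The map $r\mapsto e(u(t_x)_{x,r})\in L^2(B_1)$ is continuous. By (ii) it is precompact as $r\to0$, and it has at most two limit points. Its set of limit points is connected, so there is only one. By (ii), the convergence then holds as $r\to0$ for every $s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tips}]
We split $\Gamma_c$, up to a null set, into disjoint Borel subsets of $C^1$ arcs. By Proposition \ref{prop:diff} and \cite[3.1.8, 3.2.2]{Fe}, the corresponding parameter sets split further, up to null sets, into countably many disjoint measurable sets $E_i$ on which $f$ is bi-Lipschitz. Let $I_i=f(E_i)$, and let $p_i$ be a Lipschitz extension of $q\circ(f|_{E_i})^{-1}$. Then $\dot p_i=q'/f'=Vn$ a.e.\ in $I_i$. The area formula gives $\ell_c(t)=\sum_i\int_{I_i\cap[0,t]}|\dot p_i|$, which concludes the proof.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ALL} {\sc S.~Almi, G.~Lazzaroni, I.~Lucardesi}. {\em Crack growth by vanishing viscosity in planar elasticity}. Math. Eng. {\bf 2} (2020), 141--173.

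\bibitem{BCL} {\sc J.-F.~Babadjian, A.~Chambolle, A.~Lemenant}. {\em Energy release rate for non-smooth cracks in planar elasticity}. J. \'Ec. polytech. Math. {\bf 2} (2015), 117--152.

\bibitem{BG} {\sc J.-F.~Babadjian, A.~Giacomini}. {\em Existence of strong solutions for quasi-static evolution in brittle fracture}. Ann. Sc. Norm. Super. Pisa Cl. Sci. {\bf 13} (2014), 925--974.

\bibitem{Bo} {\sc A.~Bonnet}. {\em On the regularity of edges in image segmentation}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 13} (1996), 485--528.

\bibitem{CRS} {\sc L.~Caffarelli, J.-M.~Roquejoffre, Y.~Sire}. {\em Variational problems with free boundaries for the fractional Laplacian}. J. Eur. Math. Soc. {\bf 12} (2010), 1151--1179.

\bibitem{CCS} {\sc F.~Cagnetti, A.~Chambolle, L.~Scardia}. {\em Korn and Poincar\'e--Korn inequalities for functions with a small jump set}. Math. Ann. {\bf 383} (2022), 1179--1216.

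\bibitem{Ch} {\sc A.~Chambolle}. {\em A density result in two-dimensional linearized elasticity, and applications}. Arch. Ration. Mech. Anal. {\bf 167} (2003), 211--233.

\bibitem{CC} {\sc A.~Chambolle, V.~Crismale}. {\em Compactness and lower semicontinuity in $GSBD$}. J. Eur. Math. Soc. {\bf 23} (2021), 701--719.

\bibitem{CFM1} {\sc A.~Chambolle, G.~A.~Francfort, J.-J.~Marigo}. {\em When and how do cracks propagate?} J. Mech. Phys. Solids {\bf 57} (2009), 1614--1622.

\bibitem{CFM2} {\sc A.~Chambolle, G.~A.~Francfort, J.-J.~Marigo}. {\em Revisiting energy release rates in brittle fracture}. J. Nonlinear Sci. {\bf 20} (2010), 395--424.

\bibitem{CGP} {\sc A.~Chambolle, A.~Giacomini, M.~Ponsiglione}. {\em Crack initiation in brittle materials}. Arch. Ration. Mech. Anal. {\bf 188} (2008), 309--349.

\bibitem{CL} {\sc A.~Chambolle, A.~Lemenant}. {\em The stress intensity factor for non-smooth fractures in antiplane elasticity}. Calc. Var. PDE {\bf 47} (2013), 589--610.

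\bibitem{CFI} {\sc S.~Conti, M.~Focardi, F.~Iurlano}. {\em Integral representation for functionals defined on $SBD^p$ in dimension two}. Arch. Ration. Mech. Anal. {\bf 223} (2017), 1337--1374.

\bibitem{CFI2} {\sc S.~Conti, M.~Focardi, F.~Iurlano}. {\em Existence of strong minimizers for the Griffith static fracture model in dimension two}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 36} (2019), 455--474.

\bibitem{DM} {\sc G.~Dal Maso}. {\em Generalised functions of bounded deformation}. J. Eur. Math. Soc. {\bf 15} (2013), 1943--1997.

\bibitem{DFT} {\sc G.~Dal Maso, G.~A.~Francfort, R.~Toader}. {\em Quasistatic crack growth in nonlinear elasticity}. Arch. Ration. Mech. Anal. {\bf 176} (2005), 165--225.

\bibitem{DT} {\sc G.~Dal Maso, R.~Toader}. {\em A model for the quasi-static growth of brittle fractures: existence and approximation results}. Arch. Ration. Mech. Anal. {\bf 162} (2002), 101--135.

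\bibitem{DCL} {\sc E.~De Giorgi, M.~Carriero, A.~Leaci}. {\em Existence theorem for a minimum problem with free discontinuity set}. Arch. Ration. Mech. Anal. {\bf 108} (1989), 195--218.

\bibitem{DST} {\sc D.~De Silva, G.~Tortone}. {\em A vectorial problem with thin free boundary}. Calc. Var. PDE {\bf 62} (2023).

\bibitem{Fe} {\sc H.~Federer}. {\em Geometric measure theory}. Springer, New York 1969.

\bibitem{FL} {\sc G.~A.~Francfort, C.~J.~Larsen}. {\em Existence and convergence for quasi-static evolution in brittle fracture}. Comm. Pure Appl. Math. {\bf 56} (2003), 1465--1500.

\bibitem{FM} {\sc G.~A.~Francfort, J.-J.~Marigo}. {\em Revisiting brittle fracture as an energy minimization problem}. J. Mech. Phys. Solids {\bf 46} (1998), 1319--1342.

\bibitem{FLS} {\sc M.~Friedrich, C.~Labourie, K.~Stinson}. {\em An epsilon-regularity result for Griffith almost-minimizers in the plane}. arXiv:2310.07670.

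\bibitem{FS} {\sc M.~Friedrich, F.~Solombrino}. {\em Quasistatic crack growth in 2d-linearized elasticity}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 35} (2018), 27--64.

\bibitem{GS} {\sc R.~V.~Goldstein, R.~L.~Salganik}. {\em Brittle fracture of solids with arbitrary cracks}. Int. J. Fract. {\bf 10} (1974), 507--523.

\bibitem{Gr} {\sc A.~A.~Griffith}. {\em The phenomena of rupture and flow in solids}. Phil. Trans. Roy. Soc. London A {\bf 221} (1921), 163--198.

\bibitem{HK} {\sc V.~Hakim, A.~Karma}. {\em Laws of crack motion and phase-field models of fracture}. J. Mech. Phys. Solids {\bf 57} (2009), 342--368.

\bibitem{LL} {\sc C.~Labourie, A.~Lemenant}. {\em Uniform concentration property for Griffith almost-minimizers}. arXiv:2312.03614.

\bibitem{LLN} {\sc C.~Labourie, A.~Lemenant, M.~Nahon}. {\em Regularity of planar Griffith minimizers with connected cracks through a monotonicity formula}. Preprint (2026), arXiv:2611.09562.

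\bibitem{LT} {\sc G.~Lazzaroni, R.~Toader}. {\em Energy release rate and stress intensity factor in antiplane elasticity}. J. Math. Pures Appl. {\bf 95} (2011), 565--584.

\bibitem{Pr} {\sc D.~Preiss}. {\em Geometry of measures in $\R^n$: distribution, rectifiability, and densities}. Ann. of Math. {\bf 125} (1987), 537--643.

\bibitem{Sa} {\sc S.~Saks}. {\em Theory of the integral}. Second edition, Warszawa--Lw\'ow 1937.

\bibitem{We} {\sc G.~S.~Weiss}. {\em Partial regularity for a minimum problem with free boundary}. J. Geom. Anal. {\bf 9} (1999), 317--326.

\end{thebibliography}
\end{document}
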